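\documentclass[leqno,11pt,twoside]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{times}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\PGL}{\mathrm{PGL}}

\begin{document}

\title{Smooth components of Hilbert schemes of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the smooth irreducible components of the Hilbert scheme of complex projective space whose general member is a smooth connected curve. They are the components of plane curves, of twisted cubics and of elliptic quartics. For non-planar curves of degree at least five, the component is singular at the lexicographic generic initial ideal.
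\end{abstract}

\maketitle

\section{Introduction}
In this paper, we determine when the Hilbert scheme gives a smooth compactification of a maximal family of smooth projective curves. Piene and Schlessinger \cite{PS85} proved that the closure of the twisted cubics in $\Hilb(\PP^{3})$ is smooth, although the Hilbert scheme is singular where this component meets a second one. Vainsencher and Avritzer \cite{VA92} proved that the closure of the elliptic quartics is smooth. Both results were later explained by Bridgeland wall-crossing \cite{Sch20,Xia18,GLS18}: one starts from a smooth quiver moduli space, and each wall either leaves the main component unchanged or blows it up along a smooth center.

It is natural to ask which other curves behave in this way. We show that, apart from plane curves, there are none, in any degree, any genus and any projective space. Irreducible components always carry their reduced structure.

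\medskip
\noindent\textbf{Main Theorem.} (See also Corollary \ref{high} and Theorem \ref{low}) \textit{Let $n\geqslant3$, and let $\HH$ be an irreducible component of $\Hilb(\PP^{n}_{\CC})$ whose general member is a smooth connected curve $C$ of degree $d$ and genus $g$. Put $\delta=\binom{d-1}{2}-g$.}

\textit{$(1)$ $\HH$ is smooth if and only if $C$ is a plane curve, a twisted cubic or an elliptic quartic.}

\textit{$(2)$ If $C$ is not contained in a plane and $d\geqslant5$, then $\HH$ contains, and is singular at, the subscheme $X_{0}$ defined by}
\begin{equation*}
\left(x_{2}^{d},\ x_{1}^{\delta}x_{3},\ x_{2}x_{3},\ x_{3}^{2},\ x_{4},\dots,x_{n}\right).
\end{equation*}

\textit{$(3)$ For $d\geqslant6$, statement $(2)$ holds for every closed irreducible $\PGL(n+1)$-invariant subvariety of $\Hilb(\PP^{n})$ whose general member is such a curve, whether or not it is a component.}
\medskip

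For example, the component of rational curves of degree $d$ in $\PP^{n}$ is singular for all $d\geqslant4$ and $n\geqslant3$. So is the component of complete intersections of type $(a,b)$ in $\PP^{3}$ for all $a\geqslant2$ and $b\geqslant3$. The first list contains the rational quartics in $\PP^{3}$, whose study was proposed by Chen and Nollet \cite{CN12}. The second contains the canonical curves of genus four, whose wall-crossings were studied by Rezaee \cite{Rez21}. In \cite{Xia18}, Xia expressed the hope that his analysis of twisted cubics would extend to further cases. By $(1)$, for non-planar curves other than twisted cubics and elliptic quartics, no such analysis can present the main component as an iterated blow-up of a smooth variety along smooth centers.

Skjelnes and Smith \cite{SS23} classified the smooth Hilbert schemes of $\PP^{n}$. Smoothness of a single component is a different problem. Further smooth components, with disconnected or higher-dimensional general member, appear in \cite{CCN11,CN12,Ram22}. In the other direction, Vakil \cite{Vak06} produced arbitrarily bad singularities for specially constructed curves. To our knowledge, there was no result covering all families of smooth curves. There are two difficulties. First, the components are not classified, and in general one does not know which degenerate curves they contain. Second, deformation theory describes the whole Hilbert scheme. A large space $\mathrm{Hom}(\II_{X},\OO_{X})$ does not make any one component singular, as twisted cubics already show.

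We avoid both difficulties by constructing tangent vectors inside the closure of a single $\PGL(n+1)$-orbit. The scheme $X_{0}$ is the one defined by the lexicographic generic initial ideal of $C$. Its relation to the $\delta$ nodes of a general plane projection is known from the work of Green \cite{Gre98} and of Conca and Sidman \cite{CS05}. Sherman \cite{She07} studied the direction along which a generic degeneration approaches such a point. Our new observation is that the special degenerations, in which two nodes are aligned with the center of a second projection, force a large tangent space at $X_{0}$.

In Section $3$, we use one-parameter subgroups, in the manner of Bia{\l}ynicki-Birula \cite{BB73}, to pass from $\HH$ to a variety $\FF$ of plane curves with marked nodes. It is smooth wherever $\HH$ is. This is Theorem \ref{first}. In Section $4$, we project the nodes to a line and construct $\delta$ independent tangent vectors to $\FF$. This is Proposition \ref{key}. If $\FF$ is smooth, these vectors can be integrated, and the nodes move independently of each other. A count of zeros then gives $\delta\leqslant d$. This is Theorem \ref{second}, and together with Castelnuovo's bound it settles all degrees $d\geqslant6$. In Section $5$, we treat the remaining families. The ``if'' part of $(1)$ is not new: it is deduced there from \cite{PS85,VA92}. We make no claim about the normalization of $\HH$.

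\medskip
\noindent\textbf{Notations.} We work over $\CC$.
\begin{align*}
\PP^{k}\subset\PP^{n} &\quad \text{the subspace $x_{k+1}=\dots=x_{n}=0$},\\
\PP^{N} &\quad \text{the space of plane curves of degree $d$, with $N=d(d+3)/2$},\\
\Hilb^{\delta}(\PP^{2}) &\quad \text{the Hilbert scheme of $\delta$ points, smooth and irreducible of dimension $2\delta$},\\
(f,Z) &\quad \text{a point of $\PP^{N}\times\Hilb^{\delta}(\PP^{2})$},\\
\omega &\quad \text{the point $\left(x_{2}^{d},V(x_{2},x_{1}^{\delta})\right)$ of $\PP^{N}\times\Hilb^{\delta}(\PP^{2})$},\\
T_{X,x} &\quad \text{the Zariski tangent space of $X$ at $x$}.
\end{align*}

\section{A Brief Review on Limits and General Projections}
This section collects the standard facts that we need. Most of the argument applies to the following families.

\begin{defin}
An invariant family of type $(d,g)$ is a closed, reduced, irreducible and $\PGL(n+1)$-invariant subvariety of $\Hilb(\PP^{n})$ whose general member is a smooth connected curve of degree $d$ and genus $g$ not contained in a plane.
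\end{defin}

Since $\PGL(n+1)$ is connected, every irreducible component with such a general member is an invariant family. The Hilbert scheme embeds equivariantly into a projective space, so the next lemma applies to its subvarieties. It is an elementary case of \cite{BB73}.

\begin{lemma}
Let $\CC^{*}$ act linearly on $\PP(V)$, and let $X\subset\PP(V)$ be a closed irreducible invariant subvariety. There are a closed irreducible subvariety $X^{-}\subset X$ and an open subset $X^{\circ}\subset X$ containing it such that $r(x)=\lim_{s\to0}s\cdot x$ defines a morphism $r:X^{\circ}\longrightarrow X^{-}$ which is the identity on $X^{-}$. If $X$ is smooth at a point of $X^{-}$, then so is $X^{-}$.
\label{retract}
\end{lemma}
\begin{proof}
We may assume that $X$ spans $\PP(V)$. Write $V=V_{0}\oplus V_{+}$, where $V_{0}$ is the lowest weight space and $V_{+}$ is the sum of the others. Take $X^{\circ}=X\setminus\PP(V_{+})$ and $X^{-}=(X\cap\PP(V_{0}))_{\mathrm{red}}$. Then $r$ is the linear projection, and its image $X^{-}$ is irreducible. The last statement follows from the infinitesimal lifting criterion: a lifting to $X^{\circ}$ can be composed with $r$.
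\end{proof}

We call $X^{-}$ the limit variety. It is the closure of the limits of general points of $X$. In particular, it is preserved by every automorphism of $X$ commuting with $\CC^{*}$.

Let $C\subset\PP^{n}$ be a smooth connected non-planar curve. A general projection embeds $C$ as a non-planar curve in $\PP^{3}$. A further general projection maps it birationally onto a plane curve with exactly $\delta=\binom{d-1}{2}-g$ nodes and no other singularities \cite[IV.3]{Har77}. Castelnuovo's bound \cite[Theorem IV.6.4]{Har77} gives $d\geqslant3$ and $g\leqslant(d-2)^{2}/4$, that is,
\begin{equation}
\delta\geqslant\frac{d(d-2)}{4}.
\label{castelnuovo}
\end{equation}

\begin{lemma}
Let $C\subset\PP^{3}$ be a smooth connected non-planar curve. No three nodes of a general plane projection of $C$ are collinear.
\label{collinear}
\end{lemma}
\begin{proof}
Consider the pairs $(v,\Pi)$ consisting of a point $v\notin C$ and a plane $\Pi$ containing three distinct lines through $v$, each of which meets $C$ in at least two points. If the lemma fails, these pairs form a constructible set of dimension at least $3$. A plane contains only finitely many secant lines of $C$, so it occurs in only finitely many pairs. Hence a general plane occurs. Thus a general plane section contains six distinct points $p_{1},\dots,p_{6}$ such that the lines $p_{1}p_{2}$, $p_{3}p_{4}$ and $p_{5}p_{6}$ are concurrent.

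A general plane section has no three collinear points, and its monodromy group is the full symmetric group \cite[III.1]{ACGH85}. The concurrence therefore holds for every ordering of the six points. So the line $p_{5}p_{6}$ contains all three diagonal points of the quadrangle $p_{1}p_{2}p_{3}p_{4}$. In suitable coordinates these are $(1:1:0)$, $(1:0:1)$ and $(0:1:1)$, which are not collinear.
\end{proof}

\section{The First Degeneration}
In this section, we degenerate curves onto a plane. For a pair $(f,Z)$ with $Z\subset V(f)\subset\PP^{2}$, let $X(f,Z)\subset\PP^{n}$ be the subscheme defined by
\begin{equation*}
(f)+x_{3}I_{Z}+(x_{3}^{2},x_{4},\dots,x_{n}),
\end{equation*}
where $I_{Z}\subset\CC[x_{0},x_{1},x_{2}]$ is the ideal of $Z$. Notice that $X(\omega)=X_{0}$.

Fix an invariant family $\HH$ of type $(d,g)$. By invariance, the projection of a general member of $\HH$ by $(x_{0}:x_{1}:x_{2})$ is a general projection. It gives a pair $(f,Z)$, where $V(f)$ is an irreducible nodal curve and $Z$ is its set of nodes, no three of which are collinear. Let
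\begin{equation*}
\FF\subset\PP^{N}\times\Hilb^{\delta}(\PP^{2})
\end{equation*}
be the closure of the set of these pairs.

\begin{theorem}
The variety $\FF$ is irreducible and $\PGL(3)$-invariant, and $(f,Z)\mapsto X(f,Z)$ is a closed embedding of $\FF$ into $\HH$. If $\HH$ is smooth at $X(f,Z)$ for some $(f,Z)\in\FF$, then $\FF$ is smooth at $(f,Z)$.
\label{first}
\end{theorem}
\begin{proof}
Let $s\in\CC^{*}$ multiply the coordinates $x_{4},\dots,x_{n}$ of points by $s$. For a general member $C$ of $\HH$, this gives a family of embeddings of $C$ which extends to $s=0$, where it is the projection into $\PP^{3}$. Hence the limit variety $\HH'\subset\HH$ is an invariant family in $\Hilb(\PP^{3})$.

Next let $s$ multiply $x_{3}$, and let $\HH''$ be the limit variety of $\HH'$. It is irreducible and $\mathrm{GL}(3)$-invariant. By Lemma \ref{retract}, it is smooth at each of its points where $\HH$ is smooth. It remains to identify $\HH''$ with $\FF$.

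The complement of $(0:0:0:1)$ in $\PP^{3}$ is the relative spectrum of $\bigoplus_{k\geqslant0}\OO_{\PP^{2}}(-k)x_{3}^{k}$. The scheme $X(f,Z)$ corresponds to the graded quotient
\begin{equation}
\OO_{V(f)}\oplus\OO_{Z}(-1)x_{3}.
\label{graded}
\end{equation}
This description works in families. It shows that $X(f,Z)$ is flat over the closed subscheme $\{Z\subset V(f)\}$ of $\PP^{N}\times\Hilb^{\delta}(\PP^{2})$, and that $V(f)$ and $Z$ are recovered from the graded pieces over any base. The resulting morphism to $\Hilb(\PP^{3})$ is a proper monomorphism, hence a closed embedding.

Let $C$ be a general member of $\HH'$, let $\nu:C\longrightarrow\PP^{2}$ be its projection and let $(f,Z)$ be the associated pair. The limit of $C$ is given by the associated graded algebra of $\nu_{*}\OO_{C}$ for the filtration by degree in $x_{3}$. The part of degree $0$ is $\OO_{V(f)}$. The part of degree at most $1$ is all of $\nu_{*}\OO_{C}$, because $x_{3}$ separates the two points over each node. So the associated graded algebra is \eqref{graded}, and the limit is $X(f,Z)$. Taking closures gives $\HH''\cong\FF$.
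\end{proof}

\begin{remark}
For $n=3$, the scheme $X=X(f,Z)$ fits into an exact sequence
\begin{equation*}
0\longrightarrow\II_{Z/\PP^{3}}(-1)\longrightarrow\II_{X}\longrightarrow\OO_{\PP^{2}}(-d)\longrightarrow0.
\end{equation*}
For twisted cubics, these are the extensions created by the second wall-crossing of \cite{Xia18}. The translates of $\FF$ form the exceptional divisor along which the two components meet. The singularities found below lie on the analogue of this locus.
\end{remark}

\section{The Second Degeneration}
In this section, we degenerate the plane onto a line and prove $(3)$ of the Main Theorem. Let $\FF$ be as in Section $3$, and let $\pi:\FF\longrightarrow\Hilb^{\delta}(\PP^{2})$ be the projection.

\begin{theorem}
The point $\omega$ lies on $\FF$. If $\FF$ is smooth at $\omega$, then:

$(1)$ $\pi$ is surjective, and it is smooth at every point $(f,Z)\in\FF$ with $Z$ reduced;

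$(2)$ $\delta\leqslant d$.
\label{second}
\end{theorem}
\smallskip

\noindent\textbf{Local coordinates.} Put $x=x_{1}/x_{0}$ and $y=x_{2}/x_{0}$. Let $U\subset\PP^{N}\times\Hilb^{\delta}(\PP^{2})$ be the open set of pairs such that $y^{d}$ occurs in $f$, and $Z$ lies in $\Af^{2}=\{x_{0}\neq0\}$ and is embedded into $\Af^{1}$ by $x$. A point of $U$ is uniquely of the form
\begin{equation*}
f=y^{d}+a_{1}(x)y^{d-1}+\dots+a_{d}(x),\qquad Z=V\left(p(x),\,y-q(x)\right),
\end{equation*}
where $\deg a_{j}\leqslant j$, $p$ is monic of degree $\delta$, and $\deg q<\delta$. The coefficients of $p-x^{\delta}$, $q$ and the $a_{j}$ identify $U$ with an affine space whose origin is $\omega$.

The transformation $(x,y)\mapsto(x,sy)$ acts by $(p,q,a_{j})\mapsto(p,sq,s^{j}a_{j})$. Accordingly, we give the coefficients of $p$, $q$ and $a_{j}$ the weights $0$, $1$ and $j$. The ideal $J$ of $\FF\cap U$ is homogeneous for these weights.

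Scaling first $y$ and then $x$ to zero takes any point of $U$ to $\omega$. Moreover, any pair with $Z$ reduced can be moved into $U$ by $\PGL(3)$. Therefore
\begin{equation}
\omega\in\overline{\PGL(3)\cdot(f,Z)}\qquad\text{whenever $Z$ is reduced.}
\label{closure}
\end{equation}
In particular $\omega\in\FF$.
\smallskip

\noindent\textbf{Tangent vectors.} The following proposition is the main step. It does not assume any smoothness.

\begin{propo}
The differential of $q:\FF\cap U\longrightarrow\Af^{\delta}$ at $\omega$ is surjective.
\label{key}
\end{propo}
\begin{proof}
The translations $y\mapsto y+s$ show that the constant polynomial $1$ is in the image. For $1\leqslant m\leqslant\delta-1$, let $e_{m}\in T_{U,\omega}$ be the vector whose $q$-component is $x^{m}$ and whose other components vanish. We will prove that $e_{m}\in T_{\FF,\omega}$.

The differential at $\omega$ of a homogeneous function of weight different from $1$ vanishes on $e_{m}$. An element $\varphi\in J$ of weight $1$ has the form
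\begin{equation*}
\varphi=\varphi'(p;q)+\varphi''(p;a_{1}),
\end{equation*}
where $\varphi'$ and $\varphi''$ are polynomial in $p$ and linear in their second arguments. So we must show that $\varphi'(x^{\delta};x^{m})=0$.

Fix $(f,Z)\in\FF$ such that $f$ is irreducible and $Z=\{P_{1},\dots,P_{\delta}\}$ has no three collinear points. The lines $P_{i}P_{j}$ are distinct, and none is contained in $V(f)$. After a general projective transformation, we may assume that $Z\subset\Af^{2}$, that no two of these lines are parallel, and that none of them meets $V(f)$ at infinity.

Let $\Lambda\cong\CC^{2}$ be the space of linear forms on $\Af^{2}$. For $u\in\Lambda$ put $u_{i}=u(P_{i})$, and let $\Lambda_{ij}\subset\Lambda$ be the line $u_{i}=u_{j}$. Different pairs $\{i,j\}$ give different lines. Define
\begin{equation*}
p_{u}(x)=\prod_{i=1}^{\delta}(x-u_{i}),\qquad L_{i,u}(x)=\prod_{j\neq i}\frac{x-u_{j}}{u_{i}-u_{j}},\qquad c_{i}(u)=\varphi'(p_{u};L_{i,u}).
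\end{equation*}
The rational function $c_{i}$ on $\Lambda$ is regular outside the lines $\Lambda_{ij}$ with $j\neq i$. We claim that it is a polynomial.

Fix $i\neq j$ and a nonzero $u^{0}\in\Lambda_{ij}$. Every $c_{k}$ with $k\neq i,j$ is regular at $u^{0}$. Since $\sum_{k}L_{k,u}=1$, we have
\begin{equation}
\sum_{k}c_{k}(u)=\varphi'(p_{u};1).
\label{relation1}
\end{equation}
Hence $c_{i}+c_{j}$ is regular at $u^{0}$.

To obtain a second relation, choose $w\in\Lambda$ with $w_{i}\neq w_{j}$. For $u$ near $u^{0}$, the map $\gamma_{u}=(u,w)$ is a linear automorphism of $\Af^{2}$. The coefficient of $y^{d}$ in $f\circ\gamma_{u}^{-1}$ is the value of the leading form of $f$ on a vector spanning $\ker u$. It is nonzero at $u^{0}$, because $\ker u^{0}$ is the direction of the line $P_{i}P_{j}$. After dividing by this coefficient, the coefficient $a_{1,u}(x)$ of $y^{d-1}$ is therefore regular at $u=u^{0}$. For nearby $u\notin\Lambda_{ij}$, the pair $\gamma_{u}\cdot(f,Z)$ lies in $\FF\cap U$, with $p=p_{u}$ and $q=\sum_{k}w_{k}L_{k,u}$. Since $\varphi$ vanishes on it, we get
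\begin{equation}
\sum_{k}w_{k}c_{k}(u)=-\varphi''(p_{u};a_{1,u}).
\label{relation2}
\end{equation}
Hence $w_{i}c_{i}+w_{j}c_{j}$ is also regular at $u^{0}$. As $w_{i}\neq w_{j}$, both $c_{i}$ and $c_{j}$ are regular there. Thus each $c_{i}$ is regular on $\Lambda\setminus\{0\}$, which proves the claim.

For $m\leqslant\delta-1$, Lagrange interpolation gives $x^{m}=\sum_{i}u_{i}^{m}L_{i,u}(x)$. Therefore
\begin{equation*}
\varphi'(p_{u};x^{m})=\sum_{i}u_{i}^{m}c_{i}(u),
\end{equation*}
and this is an identity of polynomials on $\Lambda$. Setting $u=0$ gives $\varphi'(x^{\delta};x^{m})=0$ for $m\geqslant1$.
\end{proof}
\smallskip

\noindent\textbf{Moving the nodes.} We now use smoothness to turn these tangent vectors into families of plane curves.

\begin{proof}[Proof of Theorem \ref{second}]
$(1)$ Let $Y\subset\FF\cap U$ be the reduced locus where $q$ and all the $a_{j}$ vanish. We regard it as a closed subvariety of the space $\Af^{\delta}$ of monic polynomials. Scaling $y$ to zero shows that $p$ retracts $\FF\cap U$ onto $Y$. Hence $Y$ is irreducible and smooth at $\omega$, and its general member has distinct roots. Consider
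\begin{equation}
\pi|_{\FF\cap U}=(p,q):\FF\cap U\longrightarrow Y\times\Af^{\delta}.
\label{pq}
\end{equation}
This map restricts to $(\mathrm{id},0)$ on $Y$. By Proposition \ref{key}, its differential at $\omega$ is surjective. So it is smooth at $\omega$, and in particular dominant.

If $p$ has distinct roots, the values of $q$ at these roots can be prescribed arbitrarily. It follows that the rational map from $\FF$ to $\mathrm{Sym}^{\delta}\Af^{1}$ recording the $y$-coordinates of $Z$ is dominant. Since $\FF$ is invariant under exchanging $x$ and $y$, the same is true for the $x$-coordinates. Thus $Y=\Af^{\delta}$, and the target of \eqref{pq} is an open subset of $\Hilb^{\delta}(\PP^{2})$.

So $\pi$ is smooth at $\omega$. Being proper and dominant, it is surjective. Its smooth locus is open and $\PGL(3)$-invariant, so $(1)$ follows from \eqref{closure}.

$(2)$ Choose distinct $\xi_{1},\dots,\xi_{\delta}\in\CC$. For $h\in\CC^{\delta}$ let $Z_{h}=\{(\xi_{i},h_{i})\}_{i}$. The pair $(y^{d},Z_{0})$ lies in $Y$, and $\pi$ is smooth there. A local holomorphic section of $\pi$ gives polynomials $f(x,y;h)$ of degree at most $d$ in $(x,y)$, depending holomorphically on $h$ near $0$, such that $f(x,y;0)=y^{d}$ and $(f(x,y;h),Z_{h})\in\FF$.

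Among pairs with $Z$ reduced, the condition that the curve be singular at every point of $Z$ is closed. It holds at a general point of $\FF$, so $f(x,y;h)$ is singular along $Z_{h}$. Consequently
\begin{equation}
(y-h_{i})^{2}\ \text{divides}\ f(\xi_{i},y;h),\qquad y-h_{i}\ \text{divides}\ \frac{\partial f}{\partial x}(\xi_{i},y;h).
\label{divides}
\end{equation}
Substitute $h_{i}=y+\eta_{i}$ and expand in $y$ and $\eta$:
\begin{equation*}
f(x,y;y+\eta_{1},\dots,y+\eta_{\delta})=\sum_{b,m}G_{b,m}(x)\,y^{b}\eta_{1}^{m_{1}}\cdots\eta_{\delta}^{m_{\delta}},\qquad\deg G_{b,m}\leqslant d.
\end{equation*}
By \eqref{divides}, the polynomial $G_{b,m}$ vanishes at $\xi_{i}$ to order at least $2-m_{i}$. Setting every $\eta_{i}=-y$ turns the series into $y^{d}$, so $G_{b,m}\neq0$ for some $(b,m)$ with $b+\sum_{i}m_{i}=d$. Counting the zeros of this polynomial gives
\begin{equation*}
d\geqslant\sum_{i=1}^{\delta}(2-m_{i})\geqslant2\delta-d.\qedhere
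\end{equation*}
\end{proof}

\begin{corol}
Every invariant family $\HH$ of type $(d,g)$ contains $X_{0}$ and satisfies $\dim T_{\HH,X_{0}}\geqslant\delta$. If $d\geqslant6$ or $(d,g)=(5,0)$, then $\HH$ is singular at $X_{0}$.
\label{high}
\end{corol}
\begin{proof}
The first statement follows from Theorem \ref{first}, \eqref{closure} and Proposition \ref{key}. Suppose that $\HH$ is smooth at $X_{0}$. Then $\FF$ is smooth at $\omega$, so $\pi$ is surjective and $\delta\leqslant d$. This excludes $(d,g)=(5,0)$, where $\delta=6$. If $d\geqslant6$, then \eqref{castelnuovo} leaves only $d=\delta=6$ and $g=4$.

In this last case, let $\nu:C\longrightarrow V(f)$ be a general projection, with set of nodes $Z$. Since $h^{0}(\OO_{C}(1))\geqslant4$, Riemann--Roch gives $\OO_{C}(1)\cong K_{C}$. By adjunction, $\nu_{*}K_{C}\cong\II_{Z/V(f)}(3)$. Hence
\begin{equation*}
H^{0}(\PP^{2},\II_{Z}(2))\cong H^{0}(\II_{Z/V(f)}(2))\cong H^{0}(C,\OO_{C})\neq0.
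\end{equation*}
So the six nodes lie on a conic, which contradicts the surjectivity of $\pi$.
\end{proof}

\section{Curves of Low Degree}
In this section, we finish the proof of $(1)$ and $(2)$ of the Main Theorem. By \eqref{castelnuovo}, the types of non-planar curves not covered by Corollary \ref{high} are $(5,1)$, $(5,2)$, $(4,0)$, $(4,1)$ and $(3,0)$.

\begin{theorem}
Let $\HH$ be an irreducible component of $\Hilb(\PP^{n})$ whose general member is a smooth connected curve $C$ of degree $d$ and genus $g$.

$(1)$ If $(d,g)=(5,1)$ or $(5,2)$, then $\HH$ is singular at $X_{0}$.

$(2)$ If $(d,g)=(4,0)$, then $\HH$ is singular.

$(3)$ If $C$ is a plane curve, or if $(d,g)=(3,0)$ or $(4,1)$, then $\HH$ is smooth.
\label{low}
\end{theorem}

In the cases $(1)$ and $(2)$ we have $(d,\delta)=(5,5)$, $(5,4)$ or $(4,3)$, and $\FF$ can be described explicitly.

\begin{lemma}
In these three cases, $\FF$ is the closure of the set $W$ of all pairs $(f,Z)$ such that $Z$ is reduced, has no three collinear points, and is contained in the singular locus of $V(f)$. Moreover $\dim\FF=N-\delta$, and the general fiber of $\pi$ is a linear subspace of $\PP^{N}$ of dimension $N-3\delta$.
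\label{explicit}
\end{lemma}
\begin{proof}
Being singular along such a $Z$ imposes $3\delta$ independent conditions. For quartics this is clear on taking $Z$ to be the three coordinate points. If $\delta=5$, then $Z$ lies on a smooth conic. A quintic singular along $Z$ and passing through a sixth point of the conic is the union of the conic and a cubic through $Z$. So the quintics singular along $Z$ form a vector space of dimension at most $1+5=21-15$. The case $\delta=4$ follows by adding a general point. Hence $W$ is a $\PP^{N-3\delta}$-bundle over an open subset of $\Hilb^{\delta}(\PP^{2})$, and it is irreducible of dimension $N-\delta$. By Lemma \ref{collinear} we have $\FF\subset\overline{W}$, so it suffices to show that $\dim\FF\geqslant N-\delta$.

Here $d\geqslant2g+1$, so every line bundle of degree $d$ on a curve of genus $g$ is nonspecial and very ample. The smooth connected curves of type $(d,g)$ in $\PP^{n}$ therefore form an irreducible family, and all of them belong to $\HH$. Those mapped birationally onto a nodal curve by the morphism $(x_{0}:x_{1}:x_{2})$ form an open subset of $\HH$. On this subset the pair $(f,Z)$ varies continuously, so it always lies in $\FF$.

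Every irreducible plane curve of degree $d$ with exactly $\delta$ nodes and no other singularities arises in this way. Indeed, a general section of $\OO(1)$ on its normalization separates the two points over each node, and can be taken as $x_{3}$. These plane curves form a nonempty Severi variety, which has dimension $N-\delta$ \cite[Section 4.7]{Ser06}.
\end{proof}
\smallskip

\noindent\textbf{Quintics.} For these curves, we look at the fiber of $\pi$ over a set of collinear points.

\begin{proof}[Proof of Theorem \ref{low} $(1)$]
Suppose that $\HH$ is smooth at $X_{0}$. Let $Z$ consist of $\delta$ distinct points on the line $x_{2}=0$. By Theorems \ref{first} and \ref{second}, the fiber $\pi^{-1}(Z)$ is smooth of pure dimension $20-3\delta\leqslant8$. It is connected by Stein factorization, since $\FF$ is irreducible, the general fiber is connected and the base is normal. It also contains a limit of general fibers, which is a linear space of dimension $20-3\delta$. Hence it is equal to this linear space.

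Let $l$ and $m$ be general linear forms. Deform the conic $x_{2}m$ to smooth conics $Q_{s}$. Since $Z$ lies in the smooth locus of $V(x_{2}m)$, there are sets $Z_{s}\subset V(Q_{s})$ converging to $Z$. The pairs $(Q_{s}^{2}l,Z_{s})$ belong to $W$, so $(x_{2}^{2}m^{2}l,Z)\in\FF$. The forms $m^{2}l$ span the space of all cubics. Thus the linear space $\pi^{-1}(Z)$ contains a $\PP^{9}$, which is a contradiction.
\end{proof}
\smallskip

\noindent\textbf{Rational quartics.} Here we find a singular point by letting the three nodes collide.

\begin{proof}[Proof of Theorem \ref{low} $(2)$]
We have $\dim\FF=11$. Let $Z'=V(x_{1}^{2},x_{1}x_{2},x_{2}^{2})$, and let $l_{1},l_{2},l_{3}$ be pairwise independent linear forms in $x_{1},x_{2}$. For $s\neq0$, the forms $m_{1}=l_{1}$, $m_{2}=l_{2}$ and $m_{3}=l_{3}+sx_{0}$ define a triangle. Its set of vertices has ideal $(m_{1}m_{2},m_{1}m_{3},m_{2}m_{3})$ and converges to $Z'$ as $s\to0$.

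The quartic $x_{0}m_{1}m_{2}m_{3}$ and all products of two generators of this ideal are singular at the vertices. Their limits span $\CC\,x_{0}l_{1}l_{2}l_{3}\oplus\CC[x_{1},x_{2}]_{4}$. Varying the $l_{i}$, we see that $\pi^{-1}(Z')$ contains
\begin{equation*}
\PP\left(x_{0}\,\CC[x_{1},x_{2}]_{3}\oplus\CC[x_{1},x_{2}]_{4}\right)\cong\PP^{8}.
\end{equation*}

The spaces $H^{0}(\II_{Z}(2))$ form a vector bundle of rank $3$ on $\Hilb^{3}(\PP^{2})$. Choose a nowhere vanishing section $Q$ of it near $Z'$. By Lemma \ref{explicit}, $Z\mapsto(Q(Z)^{2},Z)$ is a local section of $\pi$. Its value $z$ at $Z'$ lies on the above $\PP^{8}$. So the differential of $\pi$ at $z$ has rank $6$ and a kernel of dimension at least $8$. Therefore $\dim T_{\FF,z}\geqslant14>11$. Thus $\FF$ is singular, and so is $\HH$ by Theorem \ref{first}.
\end{proof}
\smallskip

\noindent\textbf{The smooth components.} We use two published results. The closures of the twisted cubics and of the smooth elliptic quartics in $\Hilb(\PP^{3})$ are smooth and irreducible \cite{PS85,VA92}. The saturated lexicographic ideal is a smooth point of any nonempty Hilbert scheme of projective space \cite{RS97}.

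\begin{proof}[Proof of Theorem \ref{low} $(3)$]
Let $k\leqslant3$ be the dimension of the linear span of $C$, and let $\HH_{k}\subset\Hilb(\PP^{k})$ be the closure of the family of all smooth connected curves of degree $d$ and genus $g$. It is a point if $k=1$, it is $\PP^{N}$ if $k=2$, and it is one of the two components just mentioned if $k=3$. In each case it is smooth and irreducible.

We claim that every member of $\HH_{k}$ spans $\PP^{k}$ as a scheme. This is clear for $k\leqslant2$. If $k=3$ and some member is planar, the Borel fixed point theorem gives a planar Borel-fixed member $X$. In its plane, $X$ has ideal $fI_{Z}$, where $\deg f=d$ and $Z$ has length $\delta\in\{1,2\}$. Borel invariance then forces
\begin{equation*}
I_{X}=(x_{3},\,x_{2}^{d+1},\,x_{2}^{d}x_{1}^{\delta}),
\end{equation*}
which is the lexicographic ideal. So $\HH_{3}$ is the only component through $X$. But moving $Z$ off the curve deforms $X$ to a disconnected scheme, whereas all members of $\HH_{3}$ are connected. This proves the claim.

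The union of the $\PGL(n+1)$-translates of $\HH_{k}$ is the image of a bundle over the Grassmannian $\mathbb{G}(k,n)$ with fiber $\HH_{k}$. It is closed and irreducible and contains $\HH$, so it equals $\HH$. By the claim, $h^{0}(\II_{X}(1))$ is constant on $\HH$. Grauert's theorem shows that taking linear spans defines a morphism $\HH\longrightarrow\mathbb{G}(k,n)$. This morphism is equivariant, hence locally trivial. Its fiber is reduced because $\HH$ is, so the fiber is $\HH_{k}$. Therefore $\HH$ is smooth.
\end{proof}

\end{document}
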